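\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbb{I}}

\begin{document}

\title[Linear Boltzmann limit for interactions of infinite range]{Linear Boltzmann limit of a gas with interactions of infinite range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We follow a tagged particle in a three-dimensional equilibrium gas of identical Newtonian particles of size $\eps$ in the Boltzmann--Grad limit. We prove convergence, on every time interval, to the linear Boltzmann equation without angular cutoff for repulsive potentials that decay like $\exp(-q^a)$ in the distance $q$, with $a>8$. This was previously known under triple exponential decay. We also obtain the inverse power law kernels from the potentials $1/q^{s-1}$, $s>3$, screened at distance $|\log\eps|^{\beta}$, $\beta<1/4$, and the hard-sphere kernel from the unscreened potentials when $|\log\eps|^2\le s\le1/\eps$. The proof replaces the BBGKY series by a closed linear inequality for the probability that the disturbances caused by two added particles meet.
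\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The linear Boltzmann equation is
\begin{equation}\label{eq:LB}
\partial_t\varphi+v\cdot\nabla_x\varphi=L\varphi .
\end{equation}
Here $M(v)\varphi(t,x,v)$ is the distribution of a tagged particle with position $x\in\T^3=\R^3/\mathbb Z^3$ and velocity $v\in\R^3$ in a gas at equilibrium, and $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$.

For interactions of finite range, the Boltzmann equation has been derived from Newton's laws for short times \cite{Lanford,King,GST,PSS} and recently for long times \cite{DHM,DJW,OpenAI}. Equation \eqref{eq:LB} was derived for hard spheres in \cite{BLLS}, with rates in \cite{BGS,Fougeres}.

Much less is known for infinite range. Jang, Kepka, Nota and Vel\'azquez \cite{JKNV} obtain the kernel $B_s$ of the potential $1/q^{s-1}$ by the classical formal argument and prove that it tends to the hard-sphere kernel as $s\to\infty$. Linear equations without cutoff were derived for backgrounds without self-interaction in \cite{DP,ET}. Le Bihan \cite{LeBihan} derives the linearized equation with kernel $B_s$, for the covariance of equilibrium fluctuations of $N$ particles, from power laws cut off at distance $o((\log\log N)^{1/6})$. To our knowledge, the only published derivation from an interacting gas with a fixed potential of infinite range is that of Ayi \cite{Ayi}. It concerns \eqref{eq:LB} and requires a decay of the type $\exp(-\exp\exp q^4)$.

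Our main result, Theorem~\ref{thm:main}, derives \eqref{eq:LB} for every fixed repulsive potential that decays like $\exp(-q^a)$ with $a>8$, under mild regularity assumptions. It also yields $B_s$ from power laws screened at a power of $\log N$. Finally, it carries out the limit $s\to\infty$ of \cite{JKNV} at the level of particles, with no screening. We do not settle the case of a fixed unscreened power law, and we do not treat the nonlinear equation.

The proofs in \cite{BGS,Ayi,LeBihan} use a pruned series of collision trees, whose cost is doubly exponential in the number of mean free times. We compare instead the evolutions of the gas with and without one added particle, and call the region where they may differ its \emph{wake}. The probability that two wakes meet satisfies a closed linear inequality, so the cost is a single exponential. The comparison is in the spirit of disagreement percolation \cite{BM} and of the difference operators of Poisson analysis \cite{LPS}. As in \cite{BLLS,BGS}, all a priori bounds come from the invariance of the Gibbs measure.

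\subsection{Linear Boltzmann collision operator}
Let two particles of unit mass and velocities $v$ and $v_*=v+g$ interact through a nonincreasing potential $U\ge0$, with impact vector $b\in g^\perp$. The first one leaves with velocity $v'=v+J(g,b)$, where
\[
J=\frac12\Big(g-g\cos\theta-|g|\frac{b}{|b|}\sin\theta\Big),\qquad |J|\le |g|.
\]
The deviation angle is given by
\begin{equation}\label{eq:angle}
\frac{\pi-\theta}{2}=\int_0^1\frac{u\,dy}{\sqrt{1-u^2y^2-4U(q_0/y)/|g|^2}},\qquad u=\frac{|b|}{q_0},
\end{equation}
where $q_0\ge|b|$ solves $1-|b|^2/q_0^2=4U(q_0)/|g|^2$. The collision operator is
\begin{equation}\label{eq:L}
L\varphi(v)=\int_{\R^3}\int_{g^\perp}M(v+g)\,|g|\,\big(\varphi(v+J(g,b))-\varphi(v)\big)\,db\,dg .
\end{equation}
The usual kernel is defined by $|g|\,db=B\,d\sigma$, with $\sigma\in S^2$ the outgoing direction. If $U>0$ everywhere, then $\theta>0$ for all $b$ and $B$ is not integrable.

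Since $U$ is nonincreasing, the integrand in \eqref{eq:angle} is at most $(1-y^2)^{-1/2}$. The relative position therefore turns by at most $\pi$, and its angular velocity at distance $q$ is $|b||g|/q^2$. Hence the time $\tau_R$ spent at distance less than $R$, and the total impulse, satisfy
\begin{equation}\label{eq:twobody}
\tau_R\le\frac{\pi R^2}{|b||g|},\qquad |g|\,|J|\le\frac{\pi}{|b|}\sup_{q\ge|b|}q^2|U'(q)| .
\end{equation}

\subsection{The particle system}
Fix $\beta\in(0,1/4)$ and put $\ell=|\log\eps|$, $R=\ell^\beta$ and $\mu=\eps^{-2}$. The potential $U=U_\eps$ may depend on $\eps$. We assume the following.
\begin{enumerate}[label=(U\arabic*)]
\item $U\in C^2(0,\infty)$ is nonnegative and nonincreasing. Either $U(0+)=\infty$ or $U(|\cdot|)\in C^2(\R^3)$. For a fixed $K$, we have $|U'|+|U''|\le\eps^{-K}$ wherever $U\le1/\eps$.
\item $U+|U'|+|U''|\le\eta\,q^{-4}$ for $q\ge R/4$, where $\eta=\eta_\eps$ satisfies $\ell^{-2}\log\eta\to-\infty$.
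\end{enumerate}
A configuration $\omega$ is a finite set of $N$ points $z_i=(x_i,v_i)$ of $\T^3\times\R^3$, and $\omega+z$ denotes $\omega\cup\{z\}$. The particles obey
\[
\ddot x_i=-\nabla_{x_i}W,\qquad W(\omega)=\sum_{i<j}\sum_{n\in\mathbb Z^3}U\Big(\frac{|x_i-x_j+n|}{\eps}\Big).
\]
The Gibbs measure $\PP^U$ has density proportional to $e^{-W}$ with respect to the Poisson process of intensity $\mu M(v)\,dx\,dv$. It is invariant under the flow. The tagged particle is a typical particle of this gas: for a function $F$ of one trajectory we set
\[
\E_*^UF=\frac{1}{\E^UN}\,\E^U\sum_{i}F\big(z_i(\cdot)\big).
\]
Under $\E_*^U$ the tagged state has law $M\,dx\,dv$ at every time.

Write $W(z|\omega)=W(\omega+z)-W(\omega)\ge0$. The definition of $\PP^U$ gives the Georgii--Nguyen--Zessin formula \cite{NZ}
\begin{equation}\label{eq:GNZ}
\E^U\sum_{z\in\omega}G(z,\omega\setminus z)=\mu\int\E^U\big[e^{-W(z|\omega)}G(z,\omega)\big]M(v)\,dz .
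\end{equation}
In particular, the $k$-point densities are at most $\mu^kM^{\otimes k}$. It follows that $\PP^U(N>2\mu)\le e^{-c\mu}$ and that $\mu/2\le\E^UN\le\mu$.

Throughout, $T>0$ is arbitrary and fixed, and $\eps$ is small. We write $A\lesssim B$ if $A\le\eps^{-o(1)}B$, where $o(1)$ depends only on $T$ and on the constants in the assumptions.

\subsection{Outline of the article}
Section~\ref{sec:trunc} compares the tagged particle with a jump process when the potential is cut off at distance $R$. Section~\ref{sec:tail} shows that restoring the tail of the potential hardly changes the law of the tagged particle. Section~\ref{sec:limit} passes to the limit in the jump process and proves the main theorem.

\section{Limit of the gas with truncated interaction}\label{sec:trunc}
Fix a smooth nonincreasing function $\chi$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Put
\[
U^c=U\chi(\cdot/R),\qquad r=\eps R,\qquad V=10\sqrt\ell,\qquad \nu=\pi R^2V,\qquad\tau_0=\eps^{2/3}.
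\]
The symbols $\PP$, $\E$, $\E_*$ and $J^c$ refer to $U^c$, as does $W$ in this section. Since $\beta<1/4$,
\begin{equation}\label{eq:nu}
\ell^{C\nu}\lesssim1\quad\text{for every constant }C.
\end{equation}
On the collision parameters $\xi=(g,b)$ with $|b|<R$, consider the measure
\[
\kappa_v(d\xi)=M(v+g)|g|\,db\,dg .
\]
We call $\xi$ \emph{regular}, and write $\xi\in\Xi$, if $\eps^{1/8}\le|g|\le V$ and $\eps^{1/8}\le|b|<R$. Then
\begin{equation}\label{eq:regular}
\kappa_v(\Xi)\le\nu,\qquad\int M(v)\kappa_v(\Xi^c)\,dv\lesssim\eps^{1/4}.
\end{equation}
Let $w(\cdot)$ be the process that jumps from $v$ to $v+J^c(\xi)$ at rate $\ind_\Xi\,\kappa_v(d\xi)$, started from its invariant law $M$. Let $\mathcal F_t$ be the set of functions $F:L^1([0,t];\R^3)\to[0,1]$ with Lipschitz constant at most one.

\begin{theorem}\label{thm:trunc}
Assume (U1) and (U2). The velocity $v(\cdot)$ of the tagged particle in the truncated gas satisfies
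\[
\sup_{F\in\mathcal F_T}\big|\E_*F(v(\cdot))-\E F(w(\cdot))\big|\lesssim\eps^{1/4}.
\]
\end{theorem}

\begin{remark}
No monotonicity or nondegeneracy of the deviation angle is assumed. Recollisions are excluded by Galilean invariance alone, see Step 3 in the proof of Lemma~\ref{lem:meet}.
\end{remark}

\subsection{Encounters and wakes}
The \emph{history} of a configuration is its trajectory under the truncated dynamics. Two particles are \emph{in contact} if their distance is less than $r$. They exert forces on each other only at distance less than $r/2$.

Given $z=(x,v)$ and $\xi=(g,b)$, put
\[
k^\pm=k^\pm(z,\xi)=\Big(x+\eps b\pm\eps\sqrt{R^2-|b|^2}\,\frac{g}{|g|},\ v+g\Big).
\]
Thus $k^-$ is entering into contact with $z$, and $k^+$ is leaving. Let $z_u=(x+uv,v)$ be the free flight of $z$, and let $\omega_u$ be the history of a background $\omega$ of law $\PP$. We sum over the times $u$ and particles $k\in\omega_u$ such that $k$ enters (or leaves) the ball of radius $r$ around $x+uv$. For $G\ge0$,
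\begin{equation}\label{eq:flux}
\E\sum_{(u,k)}G(u,k,\omega_u\setminus k)=\int du\int\kappa_v(d\xi)\,\E\big[e^{-W(k^\mp|\omega)}G(u,k^\mp,\omega)\big],
\end{equation}
with $k^\mp=k^\mp(z_u,\xi)$. This is the flux of the invariant density through a moving hypersurface, rewritten with \eqref{eq:GNZ} and $\mu\eps^2=1$. The same computation applies to any given $C^1$ curve $\gamma$ and shows that
\begin{equation}\label{eq:touch}
\PP\big(\omega_u\text{ is in contact with }\gamma(u)\text{ for some }u\le t\big)\lesssim\eps+t\,(1+\sup|\dot\gamma|).
\end{equation}

Let $\xi\in\Xi$. By \eqref{eq:twobody}, the isolated pair $(z,k^-)$ leaves contact after a time $\tau\le\tau_0$. We denote its state at that time by $p=p(z,\xi)$. It has the form $(z',k^+(z',\xi'))$, with velocities $v'$ and $v_*'$. By Liouville's theorem and the conservation laws, the map $(v,\xi)\mapsto(v',\xi')$ preserves $|g|$, $|b|$ and the measure
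\[
\lambda=\ind_\Xi\,M(v)\,\kappa_v(d\xi)\,dv .
\]
Both $v'$ and $v'_*$ have marginals at most $\nu M$ under $\lambda$.

The two trajectories of the isolated pair and the free flight of $k^-$ form three curves. Let $y_1,y_2,y_3$ be their states at time $\tau_0$, in this order. A background is \emph{quiet} if its history has no contact with these curves up to time $\tau_0$. By \eqref{eq:touch}, this fails with probability $\lesssim\tau_0(1+|v|)$. We collect all errors of this kind in a function $e(v)$, which may change from line to line and satisfies
\begin{equation}\label{eq:e}
e(v)\lesssim\tau_0(1+|v|)+\kappa_v(\Xi^c),\qquad\int M e\,dv\lesssim\eps^{1/4}.
\end{equation}

Now run the histories of $\omega$ and of $\omega+y$. The added particle $y$ is \emph{affected} from time $0$ on. Any other particle becomes affected, and remains so, when it is in contact with an affected particle in either history. Unaffected particles move identically in the two histories. The \emph{wake} of $y$ in $\omega$ at time $t$ is the set of positions, in both histories, of the particles affected at time $t$. We say that $y$ and $\bar y$ \emph{meet} in $\omega$ if at some time their wakes are at distance less than $r$.

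\begin{lemma}\label{lem:super}
As long as $y$ and $\bar y$ do not meet in $\omega$, the following holds.
\begin{enumerate}[label=(\roman*)]
\item In the history of $\omega+y+\bar y$, the particles affected by $y$ move as in $\omega+y$, those affected by $\bar y$ move as in $\omega+\bar y$, and the others move as in $\omega$.
\item The wake of $y$ in $\omega+\bar y$ equals its wake in $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
A wake contains the unperturbed position of every affected particle of $\omega$, so the two affected sets are disjoint. Let the particles move as stated in (i). A particle affected by $y$ then has the same contacts as in the history of $\omega+y$, because the particles affected by $\bar y$ are at distance at least $r$ from it in both motions. The same holds with $y$ and $\bar y$ exchanged. An unaffected particle is in contact only with unaffected ones, both in this motion and in the history of $\omega$. So Newton's equations hold, and (i) follows by uniqueness. Item (ii) follows from (i), since no particle affected by $\bar y$ is in contact with the wake of $y$.
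\end{proof}

\subsection{The probability that two wakes meet}
Let $m_t(y,\bar y)$ be the probability under $\PP$ that $y$ and $\bar y$ meet during $[0,t]$, with $m_t=0$ for $t<0$. It is invariant under joint translations. For pairs that have just separated we set
\[
\bar m(t)=\int m_t\big(z,k^+(z,\xi)\big)\,d\lambda=\int m_t\big(p(z,\xi)\big)\,d\lambda .
\]

\begin{lemma}\label{lem:meet}
For every fixed $T$ we have $\bar m(T)\lesssim\eps^{1/4}$.
\end{lemma}

\begin{proof}
\textit{Step 1.} We first derive a closed inequality for $m_t$. Put $\rho=\eps^{1/2}$. Let $D_t(z,\bar z)$ be the indicator that the free flights of $z$ and $\bar z$ come within distance $\rho$ during $[0,t]$. We claim that
\begin{equation}\label{eq:closed}
m_t(z,\bar z)\le D_t(z,\bar z)+e(v)+e(\bar v)+I_t(z,\bar z)+I_t(\bar z,z),
\end{equation}
where, with $y_j$ and $p$ built from $(z_u,\xi)$,
\[
I_t(z,\bar z)=\int_0^tdu\int_\Xi\kappa_v(d\xi)\Big[\sum_{j=1}^3m_{t-u-\tau_0}(y_j,\bar z_{u+\tau_0})+m_{t-u}(p)\Big].
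\]

Assume $D_t=0$. The wakes can meet only if the background comes into contact with one of the two free flights. A contact at time $0$ is absorbed in $e$. Otherwise there is a first entry, at a time $u\le t$, say into contact with $z_u$. We bound the probability by summing over all entries and using \eqref{eq:flux} with $e^{-W}\le1$. The background at time $u$ is then $\omega+k^-$, where $\omega$ again has law $\PP$. We absorb in $e(v)+e(\bar v)$ the case that $\xi\notin\Xi$, that $\omega$ is not quiet, or that $\omega$ touches the flight of $\bar z$ within time $\tau_0$.

In the remaining case, the three curves stay within distance $CV\tau_0\ll\rho$ of the free flight of $z$. So the wakes do not meet before time $u+\tau_0$. Let $\omega'$ be the state of $\omega$ at that time. The histories with and without $z$ are then in the states
\[
\omega'+y_1+y_2\qquad\text{and}\qquad\omega'+y_3 .
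\]
Suppose that neither the pair $(y_1,y_2)$ nor any of the pairs $(y_j,\bar z_{u+\tau_0})$ meets in $\omega'$. By Lemma~\ref{lem:super}(ii), the wake of $\bar z$ is from now on its wake in $\omega'$. By Lemma~\ref{lem:super}(i), every particle affected by some $y_j$ in $\omega'$ lies, in both histories above, in the union of the wakes of $y_1,y_2,y_3$. All other particles move as in $\omega'$ and have no contact with this union. The wake of $z$ is thus contained in the union, and $z$ and $\bar z$ do not meet.

Since $\omega'$ has law $\PP$, this proves \eqref{eq:closed}. For the pair $(y_1,y_2)$ we have started the clock at the exit time, which is allowed because the background is quiet and stationary.

\textit{Step 2.} We iterate \eqref{eq:closed}. Let $\tau_1=\eps^{1/4}$. A regular pair $(z,k^+)$ in free flight does not return to contact before time $\tau_1$. By \eqref{eq:touch}, the background touches it during this time with probability $\lesssim\tau_1(1+|v|)$. From time $\tau_1$ on we apply \eqref{eq:closed}, and we apply it again to each term containing some $y_j$. This ends after finitely many steps, since each step uses up a time $\tau_0$.

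The measure $\ind_\Xi\kappa_v$ is at most $\nu$ times the probability measure under which $v+g$ has law $M$ and $b$ is uniform in the disc of radius $R$. The $n$-th iterate is therefore bounded by $\nu(6\nu)^n$ times an integral over $\tau_1<u_1<\dots<u_n<t$ of an expectation over the following random pair.

We start from $(z,k^+)$ with independent Maxwellian velocities and uniform $b$. At time $u_i$ we choose one of the two members and an index $j\in\{1,2,3\}$ at random, and we draw $\xi_i$ from the probability measure above. At time $u_i+\tau_0$ the chosen member is replaced by $y_j$. The pair is discarded if any parameter is not regular, or if $u_{i+1}<u_i+\tau_0$ for some $i$.

Scattering maps two independent Maxwellian velocities, with uniform $b$, to two independent Maxwellian velocities. So the velocity law of the pair is at most $M\otimes M$ at every stage. The terms $e$ are then controlled by \eqref{eq:e}, and the terms $m_{t-u}(p)$ average to at most $\bar m(t-u)$. Using \eqref{eq:nu} we obtain, for $t\le T$,
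\begin{equation}\label{eq:volterra}
\bar m(t)\le\eps^{1/4-o(1)}+\nu\sum_{n\ge0}\frac{(6\nu T)^n}{n!}\,\delta_n+2\nu\int_0^te^{6\nu u}\,\bar m(t-u)\,du .
\end{equation}
Here $\delta_n$ is the probability that the pair is not discarded and that its free flights after the $n$-th step come within distance $\rho$ at a time in $[\tau_1,T]$, maximized over the times and the discrete choices.

\textit{Step 3.} We estimate $\delta_n$. Suppose that the first member starts with velocity $v$ and is replaced $n'\le n$ times. Number its parameters $\xi_i=(g_i,b_i)$, $i\le n'$. By Galilean invariance, its velocity before the $i$-th replacement is $v+a_i$, where $a_i$ depends only on the earlier parameters. Likewise its final free flight is $x+uv+\zeta(u)$, where $\zeta$ depends only on the $\xi_i$. The joint density of $v$ and the $\xi_i$ is proportional to
\[
M(v)\prod_{i=1}^{n'}M(v+a_i+g_i).
\]
We condition on the $\xi_i$, and on the initial velocity and the parameters of the second member. Then $v$ is Gaussian with covariance $(n'+1)^{-1}\mathrm{Id}$. The flight of the second member is determined by the conditioning, up to a shift of size $r$.

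If the pair is not discarded, its relative speed is at most $(n+1)V$. An approach within $\rho$ then forces $uv$ to lie within $3\rho$ of a prescribed point of $\T^3$, for one of $C(n+1)V/\rho$ fixed times $u\in[\tau_1,T]$. The conditional density of $uv$ on the torus is at most $C(n+1)^{3/2}\tau_1^{-3}$. Hence
\[
\delta_n\le C(n+1)^{5/2}V\rho^2\tau_1^{-3}\lesssim(n+1)^{5/2}\eps^{1/4}.
\]
Insert this in \eqref{eq:volterra} and apply Gr\"onwall's lemma to $e^{-6\nu t}\bar m(t)$. We get $\bar m(T)\lesssim e^{8\nu T}\eps^{1/4}$, and \eqref{eq:nu} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:trunc}}
\begin{proof}
By \eqref{eq:GNZ}, the joint law of the tagged particle and the rest of the gas is within total variation $\lesssim\eps$ of $M\,dz\otimes\PP$. Let $\pi_v$ be the law of the velocity path of $z=(x,v)$ in the history of $\omega+z$, with $\omega$ of law $\PP$. It does not depend on $x$. Let $\pi^0_v$ be the law of the jump process started at $v$. Set
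\[
d_t(v)=\sup_{F\in\mathcal F_t}|\pi_vF-\pi_v^0F| ,
\]
which is nondecreasing in $t$. It suffices to show that $\int Md_T\,dv\lesssim\eps^{1/4}$.

Fix $v$ and $F\in\mathcal F_t$. For $u\le t$, define $F_u\in\mathcal F_{t-u}$ by evaluating $F$ on the path that equals $v$ on $[0,u]$ and then follows the argument of $F_u$. Write $F(v)$ for the value on the constant path. Differentiating $\pi^0_vF_u$ in $u$ gives
\begin{equation}\label{eq:duh0}
\pi^0_vF=F(v)+\int_0^tdu\int_\Xi\kappa_v(d\xi)\,\big[\pi^0_{v'}F_u-\pi^0_vF_u\big].
\end{equation}

Let $Y_u(\omega)$ be the value of $F_u$ on the velocity path of $z_u$ in the history of $\omega+z_u$. The function $u\mapsto Y_u(\omega_u)$ is constant on every interval on which $\omega_u$ has no contact with $z_u$. Its expectation at $u=0$ is $\pi_vF$, and its value at $u=t$ is $F(v)$. We sum over these intervals the difference of the values at the two end points, which is zero. Apart from $0$ and $t$, the right end points are entries and the left end points are exits, at which no other particle is in contact with $z_u$.

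We apply \eqref{eq:flux} to both sums. Dropping the last restriction, the factor $e^{-W}$, the parameters outside $\Xi$, and the contacts at times $0$ and $t$ costs $e(v)$. Thus
\begin{equation}\label{eq:duh}
\pi_vF=F(v)+\int_0^tdu\int_\Xi\kappa_v(d\xi)\,\E\big[Y_u(\omega+k^-)-Y_u(\omega+k^+)\big]+O(e(v)).
\end{equation}

By Lemma~\ref{lem:super}(i), the particle $k^+$ does not change the path of $z_u$ unless the two meet. Hence
\[
|\E Y_u(\omega+k^+)-\pi_v^0F_u|\le m_T(z,k^+)+d_{t-u}(v).
\]
For $k^-$, suppose that the background is quiet and that the exit pair $p$ does not meet. The tagged particle then performs the isolated collision, of duration $\tau\le\tau_0$. Afterwards it moves as if it had been added alone, with velocity $v'$, to a background of law $\PP$.

Replacing this last path by the jump process costs $d_{t-u}(v')$. Removing the delay $\tau$ then changes the path in $L^1$ by at most $\tau_0V$ times one plus the number of jumps. Therefore
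\[
|\E Y_u(\omega+k^-)-\pi^0_{v'}F_u|\le m_T(p)+d_{t-u}(v')+e(v).
\]

We subtract \eqref{eq:duh0} from \eqref{eq:duh}, take the supremum over $F$, and integrate against $M$. By Lemma~\ref{lem:meet} and the invariance of $\lambda$,
\[
\int Md_t\,dv\le\eps^{1/4-o(1)}+2\nu\int_0^t\int Md_u\,dv\,du .
\]
Gr\"onwall's lemma and \eqref{eq:nu} give the claim.
\end{proof}

\section{Stability under removal of the truncation}\label{sec:tail}
The forces neglected so far are tiny, but every collision amplifies their effect by a power of $1/\eps$. We now show that they can be restored.

\begin{theorem}\label{thm:tail}
Assume (U1) and (U2). The velocity of the tagged particle in the gas with the full potential satisfies
\[
\sup_{F\in\mathcal F_T}\big|\E^U_*F(v(\cdot))-\E F(w(\cdot))\big|\lesssim\eps^{1/8}.
\]
\end{theorem}

\begin{remark}
We do not claim that the full and the truncated dynamics stay close for all particles. We control the amplification for most particles, and we bound the number of particles disturbed by the remaining ones.
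\end{remark}

\subsection{Estimates for the truncated dynamics}
An \emph{encounter} is a maximal time interval during which two given particles are in contact. It is \emph{clean} if neither particle has another contact during it and its parameters are regular.

\begin{lemma}\label{lem:lip}
There is a constant $K_1$ with the following property. Consider the two-body motion during a clean encounter. Perturb the states at its beginning by at most $\delta$, and add forces of size at most $\delta$. If $\delta$ is below a sufficiently high power of $\eps$, then positions and velocities change by at most $\eps^{-K_1}\delta$ during the encounter.
\end{lemma}

\begin{proof}
Rescale space and time by $\eps$. The centre of mass causes no difficulty, so consider the relative position $y$, with $\ddot y=-2\nabla U^c(y)$. Call a quantity \emph{tame} if it is bounded by a fixed power of $1/\eps$.

Take any orbit that satisfies the bounds defining $\Xi$ up to a factor $2$ and starts at distance at most $2R$. Follow it for a time at most $1/\eps$. Put $q=|y|$ and $A=y\times\dot y$, so that $|A|=|b||g|$. By (U1) and (U2), the quantities $q$, $1/q$, $\dot q$, $|A|$, $1/|A|$ and the first two derivatives of $U^c$ are tame along the orbit. Moreover
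\[
\ddot q=|A|^2q^{-3}-2(U^c)'(q)\ge|A|^2q^{-3},
\]
so the vector $P=(\dot q,\ddot q)$ has tame length and tame inverse length.

Consider a solution of the linearized equation with initial data of size one, and let $\zeta$ be the variation of $q$. The variations of the first integrals $A$ and $\dot q^2/2+|A|^2/(2q^2)+2U^c(q)$ are constant and tame. Hence $\dot q\dot\zeta-\ddot q\zeta$ is tame, and so is the component of $(\zeta,\dot\zeta)$ orthogonal to $P$. The vector $(\zeta,\dot\zeta)$ solves a linear system with tame coefficients and a tame source, and $P$ solves the homogeneous system. The coefficient of $(\zeta,\dot\zeta)$ along $P$ therefore has a tame derivative and is itself tame.

Finally, $n=y/q$ solves $\dot n=q^{-2}A\times n$, whose linearization is a rotation with a tame source. So the differential of the flow is tame along all these orbits. The claim follows from the nonlinear variation of constants formula and a continuity argument.
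\end{proof}

A \emph{chain} is a sequence of encounters in which each one shares a particle with the previous one and begins after it has ended. A chain is \emph{bad} if it has at least $\ell$ encounters or contains one that is not clean. A particle is \emph{exceptional} at time $t$ if it is in contact at time $t$, or if it belongs to the last encounter of a bad chain whose encounters all intersect $[t-T-1,t]$.

\begin{lemma}\label{lem:exc}
Under $\PP$, the expected number of exceptional particles at any fixed time is $\lesssim\mu\eps^{1/4}$.
\end{lemma}

\begin{proof}
Consider the history of $\omega+z$, with $\omega$ of law $\PP$. Let $\gamma_n(t,v)$ be the probability that $z$ is in contact at time $0$, or belongs to the first encounter of a chain with the following properties: its encounters begin in $[0,t]$, and it has at least $n$ encounters or one that is not clean. Put $\gamma_0=1$. By time reversal and \eqref{eq:GNZ}, it suffices to bound $\int M\gamma_n(T+1,v)\,dv$ for $n=\lceil\ell\rceil$.

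We decompose at the first encounter of $z$, as in Step 1 of Lemma~\ref{lem:meet}. Suppose that its parameters are regular, that the background is quiet, and that $y_1$ and $y_2$ do not meet. Then this encounter is clean. By Lemma~\ref{lem:super}(i), the later encounters of any chain starting at $z$ form a chain starting at $y_1$ in $\omega'+y_1$ or at $y_2$ in $\omega'+y_2$. The same encounters are clean in both descriptions. Hence
\[
\gamma_n(t,v)\le e(v)+\int_0^tdu\int_\Xi\kappa_v(d\xi)\big[\gamma_{n-1}(t-u,v')+\gamma_{n-1}(t-u,v_*')+m_{T+2}(p)\big].
\]
Integrating against $M$, using Lemma~\ref{lem:meet} and iterating, we find
\[
\int M\gamma_n(T+1,v)\,dv\lesssim e^{2\nu(T+1)}\eps^{1/4}+\frac{(2\nu(T+1))^n}{n!}.
\]
Since $\nu=o(\ell)$, the last term is smaller than any power of $\eps$ for $n=\lceil\ell\rceil$.
\end{proof}

The next lemma is a version of the classical tree bound for dynamical clusters, cf.\ \cite{Sinai,BGSS}. We need it for two histories, and for all subconfigurations at once.

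\begin{lemma}\label{lem:cluster}
Let $k_0=\lceil20\ell\rceil$ and $h_0=c_0/\nu$, where $c_0>0$ is a small absolute constant. With $\PP$-probability at least $1-\eps^{10}$, the following holds for all $Y\subset\omega$ and $z\in Y$. Join two particles of $Y$ if they are in contact during $[0,h_0]$ in the history of $Y$ or of $Y\setminus z$. Then every connected component has at most $k_0$ particles.
\end{lemma}

\begin{proof}
Build the components by adding the contacts in chronological order, with simultaneous ones in any order. If some component exceeds $k_0$, then at an earlier stage there is a component with $k\in(k_0/2,k_0]$ particles. Up to that stage it evolves in isolation in both histories. So $\omega$ contains a set of $k$ particles, at most one of them marked as $z$, whose two isolated histories produce a connected graph by time $h_0$. The expected number of such sets is at most
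\[
(k+1)\frac{\mu^k}{k!}\int\ind_{\text{connected}}\;e^{-W}M^{\otimes k}\,dz_1\cdots dz_k ,
\]
where $W$ is the truncated potential energy and the mark is fixed.

The sets with total energy above $kV^2$ contribute at most $(k+1)(C\mu e^{-V^2/2})^k$, which is negligible. For the others, positivity of the potential gives $\sum_{i<j}|v_i-v_j|\le\sqrt2k^2V$ at all times in both histories.

The graph becomes connected through $l$ mergers at time $0$, followed by $k-1-l$ mergers at increasing times. We integrate over the relative translations of the two groups joined at each merger, starting with the last one. This change of variables has unit Jacobian, and before a merger the motion inside each group does not depend on the corresponding translation.

There are at most $k^{2l}/l!$ choices for the mergers at time $0$, and each merger has volume $\frac43\pi r^3$. A later merger in a time interval $dt$, summed over the pair and over the two histories, has volume at most $Cr^2k^2V\,dt$. The integral is therefore at most
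\[
\sum_{l=0}^{k-1}\frac{(Ck^2r^3)^l}{l!}\,\frac{(Ck^2r^2Vh_0)^{k-1-l}}{(k-1-l)!}=\frac{\big(Ck^2(r^3+r^2Vh_0)\big)^{k-1}}{(k-1)!}.
\]
Since $\mu r^2Vh_0=c_0/\pi$ and $\mu r^3\to0$, the expected number is at most $(k+1)\mu(Cc_0)^{k-1}$. Choose $Cc_0\le e^{-2}$ and sum over $k>10\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tail}}
\begin{proof}
By (U2), the potential energies of $U$ and $U^c$ differ by a nonnegative amount of at most $CN^2\eta$. Hence
\begin{equation}\label{eq:gibbs}
\PP^U\le(1+C\mu^2\eta)\,\PP\le2\,\PP .
\end{equation}
If $N\le2\mu$, the two forces on any particle differ by at most $\eps^{-4}\eta$. Choose $h$ of order $\eps^{1/8}$ such that $T/h$ is an integer. We exchange the two dynamics on one interval of length $h$ at a time.

\textit{Step 1.} Start both dynamics from the same configuration, of law $\PP^U$. We show that there is a set $B_0$ of particles with
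\begin{equation}\label{eq:B0}
\E^U|B_0|\lesssim\mu\eps^{1/4},
\end{equation}
outside of which the two motions differ by at most $\delta=\eps^{-C}\eta$ on $[0,h]$.

Call two particles \emph{linked} at time $t$ if their free flights from time $t$ come within distance $2r$ during a time $h$. Consider triples of distinct particles in which one is linked to both others. We \emph{flag} the members of such a triple in two cases: if this happens at time $0$, or if it happens in either motion at a time $t\le h$ at which one of the two linked pairs is at distance exactly $r$.

The three-point densities are at most $2\mu^3M^{\otimes3}$ at all times. So the expected number of triples of the first kind is at most $C\mu^3(r^2h)^2\lesssim\mu h^2$. By the flux through the surface $|x_i-x_j|=r$, the expected number of the second kind is at most $C\mu^3(r^2h)^2$ as well.

At time $0$, an unflagged particle is linked to at most one other particle, and this one has no further link. Let $B_0$ consist of
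\begin{itemize}
\item the flagged particles and the particles linked to them at time $0$;
\item the pairs linked at time $0$ that are closer than $2r$, or have $|g|\notin[\eps^{1/8},V]$, or have $|b|<\eps^{1/8}$;
\item all particles, if $N>2\mu$.
\end{itemize}
Then \eqref{eq:B0} holds. At time $0$ the particles outside $B_0$ form singletons and linked pairs. We claim that, in both motions, none of these groups has a contact with another particle during $[0,h]$.

Suppose that the first such contact of a group begins at time $t_*$, between its member $i$ and a particle $k$. Let $t'\le t_*$ be the last time at which $i$ or $k$ is within distance $r$ of a third particle. If there is no such time, then $i$ and $k$ have moved freely up to forces $\eps^{-4}\eta$. They are then linked at time $0$, which is impossible. If $t'=t_*$, then $i$ is flagged at time $t_*$. If $t'<t_*$, then at time $t'$ one of $i$ and $k$ is at distance $r$ from a third particle, and $i$ and $k$ are linked. So $i$ is flagged again. This proves the claim.

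Each group thus follows the truncated one- or two-body dynamics, up to forces $\eps^{-4}\eta$, with at most one encounter, and this encounter is regular. Lemma~\ref{lem:lip} gives the bound $\delta$.

\textit{Step 2.} Let $Z$ and $\tilde Z$ be the two configurations obtained at time $h$. By \eqref{eq:gibbs} and invariance, both have law at most $2\PP$. We reset the time to $0$ and evolve both by the truncated dynamics. We show that their histories stay $\eps$-close on $[0,T]$, except for a set of particles of expected size $\lesssim\mu\eps^{1/4}$.

Put $t_j=jh_0$ for $j\le j_*=\lceil T/h_0\rceil$, and note that $j_*\le C\nu$. We may assume that the conclusion of Lemma~\ref{lem:cluster} holds for both histories at all times $t_j$. Indeed, the opposite event has probability $\lesssim\eps^{10}$ and contributes $o(1)$ particles in expectation.

In the history of $Z$, let $X_j$ be the number of exceptional particles at time $t_j$. Let $n_i(t)$ be the length of the longest chain in $[0,t]$ that ends with an encounter of particle $i$. Put $\Lambda=2\eps^{-K_1}$. We construct sets $B_0\subset B_1\subset\cdots$ such that
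\begin{equation}\label{eq:close}
|z_i(t_j)-\tilde z_i(t_j)|\le\delta\Lambda^{n_i(t_j)+j}\qquad\text{for }i\notin B_j .
\end{equation}

Suppose that $B_{j-1}$ is given. Decompose $Z$ into the connected components of its contacts during $[t_{j-1},t_j]$. Let $B'$ be the union of the components that contain a member of $B_{j-1}$, or a particle that is exceptional at $t_{j-1}$ or $t_j$. By Lemma~\ref{lem:cluster},
\[
|B'|\le k_0\big(|B_{j-1}|+X_{j-1}+X_j\big).
\]
Remove the particles of $B'$ from both configurations at time $t_{j-1}$, and call the results $Y$ and $\tilde Y$. We have removed whole components, so during $[t_{j-1},t_j]$ the particles of $Y$ move exactly as in $Z$. Their encounters in this interval are clean and contained in it, and $n_i(t_j)<\ell$ for all of them.

As long as $Y$ and $\tilde Y$ differ by less than $r/4$, forces act in $\tilde Y$ only during the encounters of $Y$, and only between the two partners. A free flight multiplies the discrepancy by at most $2$. An encounter multiplies the larger of the two discrepancies by at most $\eps^{-K_1}$, by Lemma~\ref{lem:lip}. It also raises both values $n_i$ to their maximum plus one. By induction over the encounters, $Y$ and $\tilde Y$ satisfy \eqref{eq:close}. Throughout the interval they differ by at most
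\[
\delta\Lambda^{\ell+j_*+1}\le\eta\,e^{C\ell^2}.
\]
By (U2) this is smaller than every power of $\eps$, which justifies the induction.

Now put the particles of $B'$ back into $\tilde Y$, one at a time. By Lemma~\ref{lem:cluster}, applied to $\tilde Z$ at time $t_{j-1}$, each insertion changes at most $k_0$ trajectories during $[t_{j-1},t_j]$, counting the inserted one. Let $B_j$ be the set of all particles concerned. It contains $B'$, it satisfies \eqref{eq:close}, and $|B_j|\le k_0|B'|$. Consequently
\[
|B_{j_*}|\le k_0^{2j_*}\Big(|B_0|+2\sum_{j\le j_*}X_j\Big).
\]
We have $k_0^{2j_*}\lesssim1$ by \eqref{eq:nu}. Together with \eqref{eq:B0} and Lemma~\ref{lem:exc}, this gives $\E^U|B_{j_*}|\lesssim\mu\eps^{1/4}$.

\textit{Step 3.} For $0\le n\le T/h$, start from $\PP^U$, use the full dynamics on $[0,nh]$, and use the truncated dynamics afterwards. Let $S_n$ be the expectation of $\sum_iF(v_i(\cdot))$ for this motion. The state at time $nh$ has law $\PP^U$, so Steps 1 and 2 give
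\[
|S_{n+1}-S_n|\lesssim\mu\eps^{1/4}.
\]
Summing over $n$ and dividing by $\E^UN$ gives an error $\lesssim\eps^{1/8}$. Now $S_{T/h}/\E^UN=\E_*^UF$. By \eqref{eq:gibbs}, $S_0/\E^UN$ differs from $\E_*F$ by less than any power of $\eps$. Theorem~\ref{thm:trunc} completes the proof.
\end{proof}

\section{Convergence to the linear Boltzmann equation}\label{sec:limit}
It remains to pass to the limit in the jump process. For this we add one assumption.
\begin{enumerate}[label=(U3)]
\item There are $C$ and $\alpha\in(0,1]$ such that $|U_\eps'(q)|\le Cq^{-3-\alpha}$ for $q\ge2$. Moreover, $J^c(g,b)$ converges almost everywhere to a limit $J(g,b)$ as $\eps\to0$.
\end{enumerate}
Let $L$ be the operator \eqref{eq:L} for this limit, and let $L_\eps$ be the one for $J_\eps=\ind_\Xi J^c$. Let $P^\eps_t$ be the Markov semigroup generated by $v\cdot\nabla_x+L_\eps$. We write $L^1(M)$ for $L^1(M\,dx\,dv)$ and $\langle v\rangle^2=1+|v|^2$.

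A bounded function $\varphi$ is a \emph{weak solution} of \eqref{eq:LB} with datum $\varphi_0$ if, for all $t$,
\[
\int M\varphi(t)f(t)-\int M\varphi_0f(0)=\int_0^t\!\!\int M\varphi\,(\partial_uf+v\cdot\nabla_xf+Lf)\,du .
\]
Here $f$ ranges over the $C^1$ functions for which $f$, $\nabla_{x,v}f$ and $\langle v\rangle^{-1}\partial_uf$ are bounded.

\begin{lemma}\label{lem:limit}
Assume (U1)--(U3). Then $P_t^\eps$ converges strongly on $L^1(M)$ to a Markov semigroup $P_t$. For bounded $\varphi_0$, equation \eqref{eq:LB} has a unique bounded weak solution, and it is given by $\int M\varphi(t)f=\int M\varphi_0P_tf$.
\end{lemma}

\begin{proof}
By \eqref{eq:twobody}, (U2) and (U3),
\[
|g|\big(|J_\eps|+|J|\big)\le C|b|^{-2-\alpha}\qquad\text{for }|b|\ge2,
\]
and the right-hand side is integrable in $b$. Conservation of energy gives $|v'|^2\le|v|^2+|v_*|^2$. Treating $|b|<2$ and $|b|\ge2$ separately, we find $L_\eps\langle v\rangle^2\le C\langle v\rangle^2$. Hence $P_t^\eps\langle v\rangle^2\le C\langle v\rangle^2$ for $t\le T$.

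Let $f\in C^1_b$ and $f_t=P_t^\eps f$. Since $L_\eps$ is bounded on $C^1_b$, we have $f_t\in C^1_b$. Also $|f_t|+|\nabla_xf_t|\le C$. The jump $J_\eps$ does not depend on $v$, so a $v$-derivative of $L_\eps f_t$ falls either on $f_t$ or on $M$. Therefore
\[
\nabla_vf_t=P_t^\eps\nabla_vf+\int_0^tP^\eps_{t-u}G_u\,du,
\]
with
\[
G_u=\nabla_xf_u-\iint v_*M(v_*)|g|\big(f_u(v+J_\eps)-f_u(v)\big)\,db\,dg .
\]
Put $H(u)=\sup\langle v\rangle^{-2}|\nabla_vf_u|$. The same splitting in $b$ gives $|G_u|\le C(1+H(u))\langle v\rangle^2$. By Gr\"onwall's lemma, $H\le C$ on $[0,T]$, uniformly in $\eps$. It follows that
\[
\|(L-L_\eps)f_u\|_{L^1(M)}\le C\iiint M(v)M(v_*)|g|\min\big\{1,\langle v\rangle^2\langle v_*\rangle^2|J-J_\eps|\big\}\,db\,dg\,dv .
\]
This tends to zero by dominated convergence. The same holds with $L_{\eps'}$ in place of $L$, as $\eps,\eps'\to0$.

Each $P_t^{\eps'}$ is a contraction on $L^1(M)$, so Duhamel's formula shows that $P_t^\eps f$ is Cauchy there. By density this defines $P_t$. Passing to the limit in the weak formulation for $L_\eps$ gives existence. Testing any bounded weak solution against $f_{t-u}$ and letting $\eps\to0$ gives the stated formula, and hence uniqueness.
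\end{proof}

We call the Markov process with semigroup $P_t$ and initial law $M\,dx\,dv$ the \emph{linear Boltzmann process}. We can now state the main result.

\begin{theorem}\label{thm:main}
Let the gas interact through one of the following potentials.
\begin{enumerate}[label=(\roman*)]
\item A fixed nonnegative, nonincreasing $U\in C^2(0,\infty)$, with $U(0+)=\infty$ or $U(|\cdot|)\in C^2(\R^3)$, such that $|U'|+|U''|\le C(1+U)^C$ and, for some $a>8$,
\[
U+|U'|+|U''|\le Ce^{-q^a}\qquad\text{for }q\ge1 .
\]
\item $U_\eps(q)=q^{1-s}\chi(q/q_\eps)$ with fixed $s>3$, where $q_\eps\to\infty$ and $q_\eps\le|\log\eps|^{\beta_0}$ for some $\beta_0<1/4$.
\item $U_\eps(q)=q^{1-s_\eps}$ with $|\log\eps|^2\le s_\eps\le1/\eps$.
\end{enumerate}
Then, as $\eps\to0$, the finite-dimensional distributions of the tagged particle $(x(t),v(t))_{t\ge0}$ converge to those of the linear Boltzmann process. Its kernel is that of $U$ in case (i), the kernel $B_s$ of $1/q^{s-1}$ in case (ii), and the hard-sphere kernel $|v-v_*|/4$ in case (iii).

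In particular, for bounded $\varphi_0$, bounded continuous $f$ and every $t\ge0$,
\[
\E_*^U\big[\varphi_0(x(0),v(0))\,f(x(t),v(t))\big]\longrightarrow\int M(v)\,\varphi(t,x,v)\,f(x,v)\,dx\,dv,
\]
where $\varphi$ is the bounded weak solution of \eqref{eq:LB} with datum $\varphi_0$.
\end{theorem}

\begin{remark}
Case (i) includes $U(q)=q^{-p}e^{-q^a}$ for all $p\ge0$ and $a>8$. These potentials have infinite total cross-section. We do not expect the exponent $8$ to be optimal. Heuristically, however, a wake grows like $e^{cR^2t}$ and fills the whole gas once $R^2t\gg|\log\eps|$. Yukawa potentials and fixed power laws are in this regime and seem to require a different idea.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first check the assumptions. Condition (U1) and the first part of (U3) are immediate in all three cases. For (U2), take $\beta\in(2/a,1/4)$ in case (i), so that $\log\eta\le-c\,\ell^{a\beta}$ with $a\beta>2$. In case (ii) take $\beta\in(\beta_0,1/4)$, so that the tail vanishes. In case (iii) any $\beta$ works, with $\eta=3s_\eps^2(R/4)^{5-s_\eps}$.

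For the convergence of $J^c$ we use \eqref{eq:angle}, whose integrand is dominated by $(1-y^2)^{-1/2}$. In cases (i) and (ii), $U^c$ converges locally uniformly on $(0,\infty)$ to $U$ and to $q^{1-s}$, respectively. So $q_0$ and $\theta$ converge.

In case (iii) we argue as in \cite[Theorem 1(i)]{JKNV}. We have $q_0\to\max\{1,|b|\}$, and $U^c(q_0/y)\to0$ for $y<1$. Thus
\[
\theta\to\pi-2\arcsin\min\{1,|b|\},
\]
which is the scattering of spheres of unit diameter.

By Lemma~\ref{lem:limit}, the finite-dimensional distributions of the stationary process with semigroup $P^\eps_t$ converge to those of the linear Boltzmann process. It remains to compare the former with the tagged particle.

Let $\Psi$ be a bounded Lipschitz function of the states at finitely many times $t_j<T$. In both processes $x(t)=x(0)+\int_0^tv$, and $x(0)$ is uniform and independent of the velocity path. Replace each $v(t_j)$ by its average over $[t_j,t_j+\eps^{1/16}]$. After averaging over $x(0)$, the function $\Psi$ becomes a bounded function of the velocity path, with Lipschitz constant $C\eps^{-1/16}$ on $L^1$. By Theorem~\ref{thm:tail}, its two expectations differ by $\lesssim\eps^{1/16}$.

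For the jump process, the replacement costs at most $C\nu\eps^{1/16}$. For the tagged particle, stationarity and \eqref{eq:GNZ} give
\[
\E_*^U|\dot v|\le C\int_0^\infty q^2|U'(q)|e^{-U(q)}\,dq\le CR^2 ,
\]
so the replacement costs at most $CR^2\eps^{1/16}$. This proves the convergence of the finite-dimensional distributions.

The last assertion follows from Lemma~\ref{lem:limit} for continuous $\varphi_0$. It extends to bounded $\varphi_0$ by approximation in $L^1(M)$, since the initial law is $M\,dx\,dv$ for every $\eps$.
\end{proof}

\subsection{Conclusion}
We derived the linear Boltzmann equation without cutoff from a deterministic interacting gas whose potential decays like $\exp(-q^a)$ with $a>8$. The same argument gives the inverse power law kernels from screened potentials, and their hard-sphere limit from unscreened ones. The derivation for a fixed unscreened inverse power law remains open.

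\end{document}
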